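\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\g}{\mathbf g}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\su}{\mathsf u}
\newcommand{\sh}{\mathsf h}
\newcommand{\sM}{\mathsf M}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title{The Roughening Transition of the Solid-on-Solid Model on Random Planar Maps}
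\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the solid-on-solid model on random $d$-regular planar maps, for even $d\geq4$: the vertices carry integer heights, an edge has weight $e^{-\beta|h-h'|}$, and the map is sampled together with the heights. Gross and Klebanov predicted in 1990 that this model has a Kosterlitz--Thouless transition between a phase of central charge one and pure gravity. We prove this prediction, with critical point $\cosh\beta_c=d/(d-2)$. For $\beta\leq\beta_c$, the string susceptibility exponent is $0$ with a logarithmic correction, and heights divided by the logarithm of the volume have an explicit limit law. For $\beta>\beta_c$, the exponent is $-1/2$ and heights have exponential tails, whose rate vanishes like $\sqrt{\beta-\beta_c}$. The proof views the model as a decorated metric map and stops explorations in the middle of the edges.
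\end{abstract}
\maketitle

\section{Introduction}

An integer-valued height function on a planar lattice is localised at low temperature \cite{BW} and delocalised at high temperature \cite{FS}. This roughening transition is dual to the Kosterlitz--Thouless transition, and much is now known about it on $\Z^2$; see for instance \cite{Lam,OAI}. Its classical example is the solid-on-solid (SOS) model, for which we know of no formula for the critical temperature on the square lattice.

In this paper the lattice is a random planar map, chosen with probability proportional to the SOS partition function. This model is the planar limit of an infinite chain of random matrices, and it describes a string moving on a discretised line \cite{GK,Par}. Gross and Klebanov \cite{GK} predicted that it has two phases (see also \cite{Kle}). At high temperature the heights should behave like a real-valued free field, so that the surface has central charge $c=1$ as in \cite{BIPZ,KM}. At low temperature they should decouple from the map and leave pure gravity. They located the transition by a local analysis at the top of the matrix potential.

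The closest earlier work is that of Matytsin and Zaugg \cite{MZ1,MZ2}, who describe the understanding of this transition as a long-standing problem. At a physics level of rigour, they reduce the chain to a functional equation and study its solutions near a singular point. At low temperature they construct solutions for specially designed potentials, and they treat the quartic potential by a perturbative expansion. This leaves open which singularity the generating function of the maps actually meets at a given temperature. Results on finite chains \cite{Eyn,Gui} do not answer this question. Exact results are available for other height functions on maps, namely the six-vertex model \cite{Kos,BMEP,EPZJ} and the loop $O(2)$ model \cite{BBG}, and they come from solutions in closed form. For the SOS model no such solution is known and, to our knowledge, no critical exponent had been proved at any finite $\beta$.

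We determine the critical behaviour at every temperature. Our starting point is an idea of Araya, Fredes and Sep\'ulveda \cite{AFS}, which builds on Lupu's metric graphs \cite{Lupu}: when the edges of a decorated map carry random lengths and Brownian bridges, the map and its decoration have a joint Markov property for explorations that stop inside edges. They use it to characterise Boltzmann laws, and they announce a solution of the model with real-valued Gaussian decoration. We use it for integer heights, where it closes the peeling equations.

\subsection{Results for the rough phase}
Fix an even integer $d\geq4$ and $\beta>0$. An \emph{SOS map} is a pair $(\mathfrak m,h)$, where $\mathfrak m$ is a rooted planar map whose vertices all have degree $d$, and $h$ is a function from its vertices to $\Z$ that vanishes at the root vertex. Loops and multiple edges are allowed. Its weight is
\[
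\prod_{\text{edges }vv'}e^{-\beta|h(v)-h(v')|}.
\]
Let $Z_n$ be the total weight of SOS maps with $n$ vertices, and let $g_c$ be the radius of convergence of $Z(g)=\sum_{n\geq1}Z_ng^n$. The \emph{critical Boltzmann measure} $\Pi$ is the measure on SOS maps with a marked vertex that gives to each of them its weight times $g_c^N$, where $N$ is the number of vertices. We write $\sh$ for the height of the marked vertex, and we define $\beta_c>0$ and $c_d$ by
\[
\cosh\beta_c=\frac d{d-2},\qquad c_d=\frac{2d}{(d-2)^2}.
\]
For $4$-regular maps, $\beta_c=\log(2+\sqrt3)$.

\begin{thm}\label{t.rough}
Let $0<\beta\leq\beta_c$, and define $\theta\in(0,\pi]$ by $\sin(\theta/2)=\sqrt{d-2}\,\sinh(\beta/2)$. Then $\Pi$ is finite and the following hold.
\begin{enumerate}
\item As $n\to\infty$,
\[
\Pi(N>n)=\sum_{k>n}kZ_kg_c^k\sim\frac{2\pi c_d\,\theta}{\log n}.
\]
\item As $|k|\to\infty$, $\Pi(\sh=k)=c_d\,k^{-2}+O(|k|^{-3})$.
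\item Under $\Pi(\,\cdot\mid N>n)$, the variable $\theta\sh/\log N$ converges in law, as $n\to\infty$, to the density
\[
p(x)=\pi\,\frac{\pi x\coth(\pi x)-1}{\sinh^2(\pi x)}.
\]
\end{enumerate}
\end{thm}

Item (1) is the summed form of $Z_ng_c^n\approx n^{-2}(\log n)^{-2}$, the behaviour predicted for $c=1$. The parameter $\theta$ plays the role of a renormalised inverse temperature. At the transition it takes the value $\pi$ for every $d$, and it has a square-root singularity there.

\subsection{Results for the smooth phase}
At lower temperatures, both the volume exponent and the heights change.

\begin{thm}\label{t.smooth}
Let $\beta>\beta_c$. Then $\Pi$ is finite and there are $C_1,C_2,C_3,c,m(\beta)>0$ such that the following hold.
\begin{enumerate}
\item As $n\to\infty$, $\Pi(N>n)\sim C_1n^{-1/2}$.
\item As $|k|\to\infty$, $\Pi(\sh=k)\sim C_2e^{-m(\beta)|k|}$.
\item For all $n,k\geq1$, $\Pi(|\sh|>k\mid N>n)\leq C_3e^{-ck}$.
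\end{enumerate}
\end{thm}

Here item (1) is the summed form of the behaviour $n^{-5/2}$ of undecorated maps. The next result gives the Kosterlitz--Thouless exponent $1/2$ on this side of the transition.

\begin{thm}\label{t.near}
As $\beta\downarrow\beta_c$, we have $m(\beta)\sim4(d-1)^{1/4}\sqrt{\beta-\beta_c}$.
\end{thm}

\subsection{Conjectural refinements}
We obtain the singularities of the generating functions along the real axis. This is why the theorems concern the event $\{N>n\}$. We expect the corresponding statements for $\{N=n\}$, but we do not prove them. We also expect the formula for $\beta_c$ to hold for odd $d$. Finally, the maps should converge to the critical Liouville quantum gravity sphere when $\beta\leq\beta_c$ and to the Brownian sphere when $\beta>\beta_c$. We make no claim about graph distances.

\subsection{Ideas of proof}
The proof has a combinatorial part and an analytic part.

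\subsubsection*{From maps to a wave equation}
We explore the map from a boundary point of height $n-1$, and we stop on each edge when its bridge reaches the level $n$. All the new boundary values then equal $n$. Hence the peeling equations close on boundary conditions with two consecutive heights. We solve them by the factorisation used for matrix chains in \cite{Eyn}, and we obtain a form of the functional equation of \cite{Mat,MZ1}. After a conformal change of variable, it says that a periodic function $u$ satisfies
\[
u(s+i)+u(s-i)-2u(s)=(2\cosh\beta-2)\big(u(s)-u(s)^{d-1}\big).
\]
The vertex weight $g$ becomes a function of the half-period $L$ of $u$.

\subsubsection*{Following the solution}
This is a nonlocal Allen--Cahn equation. The argument of Brezis and Oswald \cite{BO} shows that its positive solutions are unique and non-degenerate, so we can follow them as $L$ grows. Either $L$ goes to infinity, which gives $c=1$, or $g$ reaches a maximum at a finite $L$. The exploration above has non-negative weights, and this forces such a maximum to be quadratic, which gives pure gravity. The alternative is decided by the linearisation at $u=1$, whose Green function is positive exactly when $\beta\leq\beta_c$.

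\medskip
Section \ref{s.prelim} fixes notation. Section \ref{s.markov} proves the Markov property and solves the model for small $g$. Section \ref{s.waves} continues the solution up to its first singularity. Theorem \ref{t.rough} is proved in Section \ref{s.rough}, and Theorems \ref{t.smooth} and \ref{t.near} in Section \ref{s.smooth}.

\section{Preliminaries}\label{s.prelim}

In this section we define maps with a boundary and the periodic functions that will count them, and we collect three classical tools. Throughout,
\[
r=e^{-\beta},\qquad\kappa=r^{-1}-r,\qquad\mu=r+r^{-1}-2.
\]
Constants $c,C>0$ may change from line to line, and depend on $d$ and $\beta$ unless we say otherwise.

\subsection{SOS maps with a boundary}
A \emph{boundary condition} is a word $w=X_{b_1}\cdots X_{b_\ell}$ in non-commuting letters $(X_n)_{n\in\Z}$. A map with boundary condition $w$ is a rooted planar map whose root vertex, called exterior, has degree $\ell$, and whose other vertices have degree $d$ and carry integer heights. As in \cite{AFS}, the $j$-th half-edge of the exterior vertex ends at its own phantom vertex, which has height $b_j$.

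Let $\g=(g_n)_{n\in\Z}$ be complex numbers and $\|\g\|=\sup_n|g_n|$. An interior vertex of height $n$ has weight $g_n$, and an edge between heights $h$ and $h'$ has weight $r^{|h-h'|}$. We denote by $\tau(w)$ the total weight of maps with boundary condition $w$, we set $\tau(1)=1$, and we extend $\tau$ linearly. It is invariant under cyclic shifts, and it vanishes on words of odd length.

There are at most $12^E$ rooted planar maps with $E$ edges \cite{Tut}. Summing the heights along a spanning forest, we see that the maps with $m$ interior vertices contribute at most
\begin{equation}\label{e.bound}
4^\ell(C_0\|\g\|)^m,\qquad C_0=12^{d/2}\coth(\beta/2),
\end{equation}
to $|\tau(w)|$. In particular $|\tau(w)|\leq2\cdot4^\ell$ when $\|\g\|$ is small.

If all $g_n$ equal $g$, then $Z(g)=g\,\tau(X_0^d)$. We will also use
\[
\Sigma(g)=\sum_{n\geq1}\Big(\frac{d-2}2\,n+2\Big)Z_ng^n,
\]
and the generating function $T_k(g)$ of SOS maps with a marked vertex of height $k$. Thus $T_k=T_{-k}$ and $\Pi(\sh=k)=T_k(g_c)$. If $g_0=(1+\varepsilon)g$ and $g_n=g$ for $n\neq0$, then
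\begin{equation}\label{e.Tk}
T_k(g)=g\,\partial_\varepsilon\tau(X_k^d)\big|_{\varepsilon=0}\qquad(k\neq0).
\end{equation}

\subsection{Waves}
Let $P(u)=(2+\mu)u-\mu u^{d-1}$.

\begin{defn}
A \emph{wave of half-period $L>0$} is an odd entire function $u$, real on $\R$, such that $u(s+L)=-u(s)$, $0<u<1$ on $(0,L)$, and
\begin{equation}\label{e.wave}
u(s+i)+u(s-i)=P(u(s)).
\end{equation}
\end{defn}

We write $\omega=\pi/L$, and $\av{\cdot}$ for the mean over $[0,2L]$. For a wave and real $s$ we set $B(s)=\im u(s+i)$, and
\[
a=u(L/2),\qquad\eta=-B'(L/2),\qquad t=\frac1{2\pi}\int_0^{2L}Bu'\,ds,\qquad A_j=\av{u^d\cos(j\omega s)}.
\]
Note that $u(L-s)=u(s)$, that $B$ is even with $B(L-s)=-B(s)$, and that $u(s\pm i)=\frac12P(u(s))\pm iB(s)$ for real $s$.

We define $\theta$ for every $\beta$ by $2\cos\theta=P'(1)=2-(d-2)\mu$. For $\beta\leq\beta_c$ we take $\theta\in(0,\pi]$, which agrees with Theorem \ref{t.rough}. For $\beta>\beta_c$ we take $\theta=\pi+i\delta$ with $\delta>0$.

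\subsection{Classical tools}
We use Pringsheim's theorem \cite[Theorem IV.6]{FlS} in the following form. If a power series with non-negative coefficients agrees on some interval $(0,\varepsilon)$ with a function that is real analytic on $(0,x_0)$, then it converges to that function on all of $(0,x_0)$.

We use Karamata's theorem \cite[Corollary 8.1.7]{BGT}. Let $\sum_nb_n<\infty$ with $b_n\geq0$, let $0\leq\alpha<1$, and let $\ell$ be slowly varying. If $\sum_nb_n(1-e^{-n/x})\sim x^{-\alpha}\ell(x)$ as $x\to\infty$, then $\sum_{k>n}b_k\sim n^{-\alpha}\ell(n)/\Gamma(1-\alpha)$.

Finally, set
\[
K(s)=\frac{\sinh((\pi-\theta)s)}{2\sin\theta\,\sinh(\pi s)},\qquad\chi(s)=\frac{\cosh((\pi-\theta)s)}{\sinh(\pi s)},
\]
with $K(s)=s/(2\sinh\pi s)$ when $\theta=\pi$. Both functions are real, and for $\nu\in\R$ we have \cite[\S3.981]{GR}
\begin{equation}\label{e.fourier}
\int_\R K(s)e^{i\nu s}ds=\frac1{2\cosh\nu-2\cos\theta},\qquad\int_0^\infty\chi(s)\sin(\nu s)\,ds=\frac{\sinh\nu}{2\cosh\nu-2\cos\theta}.
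\end{equation}

\section{SOS maps: Markov property and peeling equations}\label{s.markov}

In this section the vertex weights are small. We first prove a Markov property at a given level. We then use it to solve the peeling equations, and we express the solution through a wave.

\subsection{Markov property: stopping at a level}
The identity
\[
r^{|h-h'|}=\beta\int_0^\infty e^{-\beta^2w/2}\,\frac{e^{-(h-h')^2/2w}}{\sqrt{2\pi w}}\,dw
\]
shows that the SOS model is the vertex marginal of the Boltzmann decorated metric map of \cite{AFS}, with counting measure on $\Z$ as base measure. By the reflection principle, the bridges that visit the level $n$ contribute $r^{|h-n|}r^{|n-h'|}$ to this weight. The next proposition is the Markov property of \cite{AFS} for the exploration stopped at that level. We give a direct proof, since we need the signs and sizes of the coefficients.

\begin{prop}\label{p.markov}
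For each $n\in\Z$ there are odd series $f_n^\pm(x)=\sum_kf_{n,k}^\pm x^k$, where each $f^\pm_{n,k}$ is a power series in $\g$ with non-negative coefficients, such that
\begin{align*}
\tau(X_{n-1}w)&=\tau(f_n^-(X_n)w)&&\text{if all letters of $w$ have index at least $n$},\\
\tau(X_{n+1}w)&=\tau(f_n^+(X_n)w)&&\text{if all letters of $w$ have index at most $n$}.
\end{align*}
For every $R$, we have $f_n^\pm(x)\to rx$ as $\|\g\|\to0$, uniformly in $n$ and in $|x|\leq R$.
\end{prop}

\begin{proof}
By symmetry we only treat $f_n^-$. Split the weight of each edge as
\[
r^{|h-h'|}=r^{|h-n|}r^{|n-h'|}+\big(r^{|h-h'|}-r^{|h-n|}r^{|n-h'|}\big),
\]
and mark the edge as \emph{cut} or \emph{open} according to the term chosen. The second term is non-negative, and it vanishes unless $h$ and $h'$ lie strictly on the same side of $n$.

Let $\mathcal K$ be the set of vertices joined to the first phantom vertex by open edges. They all have height less than $n$, so $\mathcal K$ contains no other phantom vertex. We reveal $\mathcal K$, its heights and its open edges. At each end in $\mathcal K$ of a cut edge, we also reveal a stub ending at a \emph{tip} of height $n$. A stub starting at height $h$ receives the weight $r^{n-h}$. What remains of a cut edge has weight $r^{|n-h'|}$ if it joins a tip to a vertex of height $h'$ outside $\mathcal K$, and weight $1$ if it joins two tips. In both cases this is the ordinary weight of an edge, once tips are regarded as phantom vertices. The marks of the edges with no end in $\mathcal K$ are unconstrained, so these edges keep their ordinary weight.

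The revealed part is a connected plane graph. Its outer face, the one containing the exterior vertex, is filled by a map with boundary condition $X_n^kw$, where $k$ is the number of tips in that face. Every other face is filled by a map whose boundary condition is a power of $X_n$. Conversely, a revealed part and any such fillings glue into exactly one marked configuration, and the weights multiply. The identity follows, with $f_{n,k}^-$ the total weight of revealed parts having $k$ tips in the outer face and all other faces filled.

These objects are among the marked configurations counted by $\tau(X_{n-1}X_n^k)$, so $k$ is odd. By connectedness they have at least $(k-1)/(d-2)$ interior vertices. The only one with no interior vertex is a single stub, of weight $r$. The last assertion now follows from \eqref{e.bound}.
\end{proof}

\begin{rem}
An edge between two vertices below the level $n$ must be allowed to reach that level. If the exploration only looked at the heights of vertices, two tips could never be joined by an edge, and the holes would not be filled by unconstrained maps.
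\end{rem}

\subsection{Solving the peeling equations}
Following the edge of the first phantom vertex gives Tutte's equation
\[
\tau(X_nw)=\sum_{b\in\Z}r^{|n-b|}\Big(\sum_{w=w_1X_bw_2}\tau(w_1)\tau(w_2)+g_b\,\tau(X_b^{d-1}w)\Big).
\]
Since $(2+\mu)r^{|n|}-r^{|n-1|}-r^{|n+1|}=\kappa\1_{n=0}$, we deduce that
\begin{equation}\label{e.peeling}
\tau\big((P_n(X_n)-X_{n-1}-X_{n+1})w\big)=\kappa\sum_{w=w_1X_nw_2}\tau(w_1)\tau(w_2),
\end{equation}
where $P_n(x)=(2+\mu)x-\kappa g_nx^{d-1}$.

In the rest of this section, $R$ is as large as we wish and $\|\g\|$ is small depending on $R$. All limits are taken as $\|\g\|\to0$, and they are uniform in $n$. For $4<|x|<R$, define
\[
G_n(x)=\sum_{j\geq0}\tau(X_n^j)x^{-j-1},\qquad W_n=P_n-f_n^+-f_n^-,\qquad\Delta_n=(W_n-2\kappa G_n)^2.
\]
By \eqref{e.peeling} with $w=X_n^j$ and Proposition \ref{p.markov}, the Laurent series $W_nG_n-\kappa G_n^2$ has no negative powers of $x$. Hence $\Delta_n$ extends to an even holomorphic function on $|x|<R$. For $\g=0$ we have $W_n=\kappa x$ and $G_n=\frac12(x-\sqrt{x^2-4})$, so $\Delta_n\to\kappa^2(x^2-4)$ on this disc. By Rouch\'e's theorem,
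\begin{equation}\label{e.onecut}
W_n-2\kappa G_n=2M_n(x)\sqrt{x^2-4\gamma_n^2},
\end{equation}
where $\gamma_n\to1$, and $M_n$ is even, holomorphic and converges to $\kappa/2$. Consequently, the functions
\[
Y_n=f_n^++\kappa G_n\qquad\text{and}\qquad\widetilde Y_n=P_n-f_n^--\kappa G_n
\]
are the two branches of $\frac12(P_n+f_n^+-f_n^-)\mp M_n\sqrt{x^2-4\gamma_n^2}$.

\begin{prop}\label{p.henon}
Fix $\rho$ large enough. If $\|\g\|$ is small, then for all $n$ and all $x$ near the circle $|x|=\rho$,
\begin{equation}\label{e.henon}
x+Y_{n+1}(Y_n(x))=P_{n+1}(Y_n(x)).
\end{equation}
\end{prop}

\begin{proof}
Let $H(x,y)=\sum_{j,k\geq0}\tau(X_n^jX_{n+1}^k)x^{-j-1}y^{-k-1}$ for $|x|,|y|>4$. Apply \eqref{e.peeling} to $w=X_{n+1}^kX_n^j$, and replace $X_{n-1}$ by $f_n^-(X_n)$. Summing over $j$ and $k$ shows that
\[
(P_n-f_n^-)(x)H-(yH-G_n(x))-\kappa G_n(x)H=(\widetilde Y_n(x)-y)H+G_n(x)
\]
has no negative powers of $x$. The same is then true of
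\[
(\widetilde Y_n(x)-y)(1-\kappa H)=(P_n-f_n^-)(x)-y-\kappa\big[(\widetilde Y_n(x)-y)H+G_n(x)\big].
\]
Exchanging the roles of the two levels, $(P_{n+1}(y)-Y_{n+1}(y)-x)(1-\kappa H)$ has no negative powers of $y$. Therefore
\[
E(x,y)=(\widetilde Y_n(x)-y)\,\big(P_{n+1}(y)-Y_{n+1}(y)-x\big)\,(1-\kappa H(x,y))
\]
extends holomorphically to the bidisc $|x|,|y|<R$.

Take $R$ so large that both branches of $Y_n$ have modulus less than $R$ on $|x|<2\rho$. Near $|x|=\rho$, the values $\widetilde Y_n(x)$ and $Y_n(x)$ are close to $x/r$ and $rx$, so they have modulus greater than $4$ and the product formula for $E$ applies. It gives $E(x,\widetilde Y_n(x))=0$. Continuing around a branch point, we obtain $E(x,Y_n(x))=0$. At $y=Y_n(x)$ the first factor of $E$ is non-zero, and so is the third because $|H|\leq2(|x|-4)^{-1}(|y|-4)^{-1}$. Hence the second factor vanishes.
\end{proof}

\subsection{The solution for small weights}
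We now take all $g_n$ equal to $g>0$ and drop the index $n$, writing $P_g$ for $P_n$. By the symmetry $h\mapsto-h$, we have $f^+=f^-$. Set
\[
\zeta=(\kappa g/\mu)^{1/(d-2)},\qquad L_0=\pi/\beta,
\]
so that $\zeta P_g(x/\zeta)=P(x)$.

\begin{prop}\label{p.small}
For small $g>0$ there is a wave $u$, whose half-period $L$ is continuous in $g$ and tends to $L_0$ as $g\to0$, such that $t=\kappa\zeta^2$ and
\begin{align}
t^2Z(g)&=\frac\mu{2\pi}\int_0^{2L}u^dBu'\,ds,\label{e.Z}\\
T_k(g)&=\frac{\mu^2}{d\,t^2}\sum_{j\geq1}jA_j^2e^{-j\omega|k|}&&(k\neq0),\label{e.T}\\
B(s)&=M(u(s)/\zeta)\sqrt{a^2-u(s)^2}&&(|s|\leq L/2).\label{e.BM}
\end{align}
\end{prop}

\begin{proof}
Define
\[
\sx(z)=\gamma(z+1/z),\qquad\sy(z)=\tfrac12P_g(\sx(z))-\gamma(z-1/z)M(\sx(z)).
\]
Then $\sy=Y\circ\sx$ for $|z|>1$, and $\sy(z)+\sy(1/z)=P_g(\sx(z))$. As $g\to0$, these functions converge to $z+1/z$ and $rz+1/(rz)$ on compact subsets of $\C^*$. In particular $\sx-r\sy\to(1-r^2)z$ is injective on any given annulus when $g$ is small. So the equation
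\[
(\sx-r\sy)\circ\iota=\sy-r\sx
\]
defines a holomorphic function $\iota$, which converges to $1/(rz)$ on compact subsets of $\C^*$.

Take $|z|>1$ with $|\sx(z)|$ close to $\rho$, and let $|z'|<1$ satisfy $\sx(z')=\sy(z)$. Equation \eqref{e.henon} says that $\sy(z')=\sx(z)$, whence $z'=\iota(z)$. By analytic continuation,
\[
\sx\circ\iota=\sy\qquad\text{and}\qquad\sy\circ\iota=\sx
\]
on any given annulus, for $g$ small. It follows that $\iota$ is an involution. It commutes with $z\mapsto\bar z$ and with $z\mapsto-z$.

Let $\Omega$ be the ring domain between the unit circle $\T$ and $\iota(\T)$. There are $L>0$ and a conformal map $\Theta$ from the cylinder $\{0<\im s<1\}/2L\Z$ onto $\Omega$. It extends holomorphically across the boundary, and we normalise it so that it sends $\R$ to $\T$, clockwise, with $\Theta(L/2)=1$. The modulus of $\Omega$ is continuous in $g$, and $\Omega$ tends to $\{1<|z|<e^\beta\}$. This gives the assertions on $L$. The three symmetries of $\Omega$ are automorphisms of the cylinder, and our normalisation identifies them:
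\[
\overline{\Theta(s)}=\Theta(L-\bar s),\qquad-\Theta(s)=\Theta(s+L),\qquad\iota(\Theta(s))=\Theta(L+i-s).
\]

Let $\su=\sx\circ\Theta$. It is real on $\R$, so it extends by reflection to $|\im s|\leq1$. It satisfies $\su(L-s)=\su(s)=-\su(s+L)$, and $0<\su\leq2\gamma$ on $(0,L)$. For real $s$,
\[
\sy(\Theta(s))=\su(L+i-s)=\su(s-i),\qquad\sy(1/\Theta(s))=\sy(\Theta(L-s))=\su(s+i).
\]
Thus $\su(s+i)+\su(s-i)=P_g(\su(s))$, and this equation extends $\su$ to an entire function. Hence $u=\zeta\su$ is a wave when $g$ is small, and $a=2\gamma\zeta$. Taking imaginary parts in the definition of $\sy$ gives \eqref{e.BM}. Moreover,
\[
\kappa\,\tau(X_0^k)=\frac1{2\pi i}\oint_\T\sx^k\sy\,d\sx=\frac{\zeta^{-k-2}}{2\pi}\int_0^{2L}u^kBu'\,ds.
\]
The cases $k=0$ and $k=d$ give $t=\kappa\zeta^2$ and \eqref{e.Z}. Since $g\zeta^{-d}=\mu/t$, formula \eqref{e.T} follows from \eqref{e.Tk} and the next claim.

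\begin{claim}\label{c.two}
Let $g_0=(1+\varepsilon)g$ and $g_n=g$ for $n\neq0$, and let a dot denote $\partial_\varepsilon$ at $\varepsilon=0$. Let $\mathsf A_j=\zeta^{-d}A_j$. For $n\geq1$,
\[
\dot\tau(X_n^d)=\frac gd\sum_{j\geq1}j\mathsf A_j^2e^{-j\omega n}.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{c.two}]
Differentiate \eqref{e.henon} in $\varepsilon$ and in $x$, and compare the results. With $y=Y(x)$, we get
\begin{equation}\label{e.forms}
\dot Y_n(x)\,dx=(\dot Y_{n+1}-\dot P_{n+1})(y)\,dy.
\end{equation}
By \eqref{e.onecut}, $\dot Y_n$ is a holomorphic function minus $\dot\Delta_n/(8M\sqrt{x^2-4\gamma^2})$. The square root equals $z\,\sx'(z)$. Hence $\dot Y_n(\sx)\,d\sx$ extends to a holomorphic one-form on a large annulus in $z$. It is bounded uniformly in $n$, by Cauchy's estimates in $\varepsilon$. Denote its pull-back under $\Theta$ by $\alpha_n(s)\,ds$.

In the coordinate $z$, the map $x\mapsto y$ is $1/\iota$, and it sends $\Theta(s+i)$ to $\Theta(s)$ for real $s$. Also $\dot P_n=-\kappa gx^{d-1}\1_{n=0}$. By analytic continuation, \eqref{e.forms} becomes
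\[
\alpha_n(s+i)=\alpha_{n+1}(s)+\1_{n=-1}\frac{\kappa g}d(\su^d)'(s).
\]
Write $\alpha_n(s)=\sum_j\alpha_{n,j}e^{ij\omega s}$. Then $\alpha_{n+1,j}=e^{-j\omega}\alpha_{n,j}$ for $n\neq-1$, and these numbers are bounded in $n$. So $\alpha_{n,j}=0$ when $j<0\leq n$ and when $n<0<j$. The equation for $n=-1$ then gives
\[
\alpha_{n,j}=-\frac{\kappa g}d\,ij\omega\,\mathsf A_je^{-j\omega n}\qquad(j>0,\ n\geq0).
\]
Finally $\alpha_{n,0}=0$, because $\oint Y_n\,dx=2\pi i\kappa$ does not depend on $\varepsilon$. We conclude by inserting these coefficients in $\kappa\dot\tau(X_n^d)=-\frac1{2\pi i}\int_0^{2L}\su^d\alpha_n\,ds$.
\end{proof}
This completes the proof of the proposition.
\end{proof}

The positivity in Proposition \ref{p.markov} has the following consequence, which will determine the type of the singularity.

\begin{lemma}\label{l.signs}
Write $M(x)=\sum_{l\geq0}M_{2l}(g)x^{2l}$. For every $l\geq1$, the function $-M_{2l}(g)-\frac12\kappa g\1_{2l=d-2}$ is a power series in $g$ with non-negative coefficients.
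\end{lemma}

\begin{proof}
We have $W=\kappa x-\sum_{k\text{ odd}}w_kx^k$, where $w_k=2(f_k-r\1_{k=1})+\kappa g\1_{k=d-1}$ has non-negative coefficients and no constant term. Multiply \eqref{e.onecut} by $(x^2-4\gamma^2)^{-1/2}=\sum_j\binom{2j}j\gamma^{2j}x^{-2j-1}$. The coefficients of $x^{-2}$ and $x^{2l}$ give
\[
\gamma^2=1+\frac1{2\kappa}\sum_{j\geq1}w_{2j-1}\binom{2j}j\gamma^{2j},\qquad-2M_{2l}=\sum_{j\geq0}w_{2l+2j+1}\binom{2j}j\gamma^{2j}.
\]
By induction on the order in $g$, the first identity shows that $\gamma^2$ has non-negative coefficients. The second one then proves the lemma.
\end{proof}

\section{Waves: continuation and first singularity}\label{s.waves}

In this section we follow the wave of Proposition \ref{p.small} as its period grows. We show that there are only two ways for this to end, and we derive the formula that will decide between them.

\subsection{Uniqueness and analyticity}
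Let $J$ be the Fourier multiplier $\cosh^{-2}(\nu/2)$. By \eqref{e.fourier}, it is the convolution with $J(s)=2s/\sinh(\pi s)$. Equation \eqref{e.wave} is equivalent to
\begin{equation}\label{e.fixed}
u=JF(u),\qquad F(u)=u+\frac\mu4(u-u^{d-1}).
\end{equation}
Let $\I$ be the set of half-periods of waves.

\begin{lemma}\label{l.basic}
The set $\I$ is an open subset of $(L_0,\infty)$. For $L\in\I$ the wave $u_L$ is unique, and $u_L(s)$ is analytic in $(L,s)\in\I\times\C$. Furthermore:
\begin{enumerate}
\item $u_L''<0$ on $(0,L)$. In particular $u_L'>0$ on $(-L/2,L/2)$ and $a=\max_\R u_L$.
\item $1-u_L(s)\leq Cs^{-2}$ for $0<s\leq L/2$, where $C$ is independent of $L$ and locally bounded in $\beta$.
\item The waves with $L$ in a bounded set are uniformly bounded on every horizontal strip.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_2$ be the multiplier $(\nu/2)^2/\sinh^2(\nu/2)$. Both $J$ and $J_2$ are infinite products of factors $(1+\nu^2/b^2)^{-1}$, so each is of the form $\mathbb E[e^{-\nu^2\xi}]$ for a positive random variable $\xi$. On odd $2L$-periodic functions they are therefore averages of the Dirichlet heat semigroup of $(0,L)$, and they have strictly positive kernels on $(0,L)^2$. Since \eqref{e.wave} gives $-u''=\mu J_2(u-u^{d-1})$, we obtain (1). Integrating \eqref{e.wave} against $\sin(\omega s)$ gives $2\cosh\omega<2+\mu$, that is, $L>L_0$.

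Let $Q=F(u)/u=1+\frac\mu4(1-u^{d-2})$. The compact self-adjoint operator $Q^{1/2}JQ^{1/2}$ on $L^2(0,L)$ has a positive kernel, and it fixes the positive function $Q^{1/2}u$. By the Perron--Frobenius theorem its norm is $1$. Thus, as quadratic forms on $L^2(0,L)$,
\begin{equation}\label{e.PF}
J\leq Q^{-1}\qquad\text{and}\qquad J^{-1}\geq Q.
\end{equation}
If $u_1,u_2$ are two waves with the same $L$, then $\av{Q_2u_2^2}=\av{u_2J^{-1}u_2}\geq\av{Q_1u_2^2}$. Adding the symmetric inequality gives $\av{(Q_2-Q_1)(u_2^2-u_1^2)}\geq0$. As $Q$ is strictly decreasing in $u^2$, we get $u_1=u_2$.

For (2) we may assume that $s\geq\pi$. Test the first inequality of \eqref{e.PF} on the function $\sin(\pi x/s)\1_{0\leq x\leq s}$. Since $\cosh^{-2}(\nu/2)\geq1-\nu^2/4$ and $Q$ decreases on $[0,s]$, we find $1-\pi^2/(4s^2)\leq1/Q(s)$. This implies (2).

Let $\mathcal A_\rho$ be the Banach algebra of Fourier series $\sum_ju_je^{ij\omega s}$ with norm $\sum_j|u_j|e^{\rho|j|}$. The operator $J$ maps bounded functions into $\mathcal A_0$, and maps $\mathcal A_\rho$ into $\mathcal A_{\rho+\omega}$. Iterating \eqref{e.fixed} proves (3), and shows that every bounded periodic solution is entire.

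Fix $\rho$, and regard \eqref{e.fixed} as an analytic equation for $\omega$ and the Fourier coefficients, in the subspace of $\mathcal A_\rho$ with the symmetries of a wave. Its differential in $u$ is the identity minus a compact operator. If $\phi=J(F'(u)\phi)$, then $\av{F'(u)\phi^2}\geq\av{Q\phi^2}$ by \eqref{e.PF}. Since $F'(u)<Q$ on $(0,L)$, this forces $\phi=0$. So the implicit function theorem gives an analytic family of solutions near any $L\in\I$. They are waves, because $u'(0)>0$ and $a<1$. As $\rho$ is arbitrary, the lemma follows.
\end{proof}

From now on $a$, $\eta$, $t$ and $A_j$ are analytic functions of $L\in\I$, and primes on them denote derivatives in $L$. In view of \eqref{e.BM}, we define $\sM$ by
\[
B(s)=\sM(u(s),L)\sqrt{a^2-u(s)^2}\qquad(|s|\leq L/2).
\]
Around $s=L/2$, the function $u$ is even with $u''\neq0$, and $B$ is odd. Hence $\sM$ is analytic in $(x,L)$ up to and including $x=\pm a$, and
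\begin{equation}\label{e.etaM}
\eta=\sM(a,L)\sqrt{a\,|u''(L/2)|}.
\end{equation}

\subsection{Variation with the period}
The first assertion below is the analogue of the constancy of a Wronskian. In the language of matrix models it is the planar string equation.

\begin{lemma}\label{l.var}
Let $\psi=\partial_Lu_L$. The function $\psi(s+i)u'(s)-\psi(s)u'(s+i)$ is constant, equal to $i\W$ with $\W=a'\eta$. Moreover,
\begin{equation}\label{e.var}
t'=\frac L\pi\,a'\eta,\qquad\frac d{dL}\Big(\frac1{2\pi}\int_0^{2L}u^dBu'\,ds\Big)=t'\av{u^d},\qquad\frac{d\av{u^d}}{d\omega}=-\frac{2d}{\mu(d-2)}\,t.
\end{equation}
\end{lemma}

\begin{proof}
Both $\psi$ and $u'$ solve $\phi(s+i)+\phi(s-i)=P'(u(s))\phi(s)$, so the function in the statement has period $i$. Differentiating $u_L(s+L)=-u_L(s)$ gives
\begin{equation}\label{e.quasi}
\psi(s+L)=-\psi(s)+u'(s),
\end{equation}
so it also has period $L$. Being entire, it is constant. For real $s$ it equals $i(u'\,\partial_LB-\psi B')$, and at $s=L/2$ this is $ia'\eta$.

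For $k\geq0$, the integral $\int_0^{2L}u^kBu'\,ds$ is a line integral over the closed curve $(u,B)$. Its derivative in $L$ is therefore $\int_0^{2L}u^k(u'\,\partial_LB-\psi B')\,ds=2L\W\av{u^k}$. This gives the first two formulas.

For the third, let $u_j$ be the Fourier coefficients of $u$, and set
\[
\mathcal E=\sum_j(\cosh(j\omega)-1)|u_j|^2-\frac\mu2\av{u^2}+\frac\mu d\av{u^d}.
\]
Equation \eqref{e.wave} says that $\mathcal E$ is stationary in $(u_j)$. Hence $d\mathcal E/d\omega=\sum_jj\sinh(j\omega)|u_j|^2=t$. Integrating \eqref{e.wave} against $u$ shows that $\mathcal E=-\frac{\mu(d-2)}{2d}\av{u^d}$.
\end{proof}

\subsection{The branch that counts maps}
Set $g(L)=\frac\mu\kappa(t(L)/\kappa)^{(d-2)/2}$, which is the relation $t=\kappa\zeta^2$ solved for $g$. By Proposition \ref{p.small}, $\I$ contains an interval $(L_0,L_1)$ on which \eqref{e.Z}--\eqref{e.BM} hold with $g=g(L)$. Differentiate \eqref{e.Z} using \eqref{e.var}. Since $t$ is analytic and not constant, we may divide by $t'$, and we obtain
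\begin{equation}\label{e.Sigma}
t\,\Sigma(g(L))=\mu\av{u^d}.
\end{equation}
The left side is a smooth increasing function of $t$, and the right side has a positive derivative in $L$. Thus $t'>0$ on $(L_0,L_1)$. Also $\eta>0$ there by \eqref{e.etaM}, since $M$ is close to $\kappa/2$.

Let $(L_0,L_*)$ be the largest interval of this form that is contained in $\I$ and on which $t'>0$. On it, $a'$ and $\eta$ do not vanish, so both are positive. The function $g(L)$ is an analytic diffeomorphism from $(L_0,L_*)$ onto an interval $(0,g_*)$. Pringsheim's theorem now gives the following solution of the model.

\begin{prop}\label{p.global}
We have $g_*\leq g_c$, and \eqref{e.T} and \eqref{e.Sigma} hold with $g=g(L)$ for every $L\in(L_0,L_*)$.
\end{prop}

The same theorem carries the positivity of Lemma \ref{l.signs} along the branch.

\begin{lemma}\label{l.shape}
For $L\in(L_0,L_*)$, we have
\begin{equation}\label{e.Mdec}
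\partial_x\sM(x,L)\leq-\tfrac12\mu(d-2)x^{d-3}\qquad(0\leq x\leq a).
\end{equation}
Moreover $B\geq0$ on $[0,L/2]$, $B'\leq0$ on $[0,L]$, and
\begin{equation}\label{e.rect}
\im u'(x+i\sigma)<0\quad\text{and}\quad u'(i\sigma)\geq u'(0)>0\qquad(0<x<L,\ 0<\sigma<1).
\end{equation}
\end{lemma}

\begin{proof}
The coefficient of $x^{2l}$ in $\sM(x,L)$, multiplied by $\zeta^{2l}$, is analytic in $g\in(0,g_*)$ and equals $M_{2l}(g)$ for small $g$. By Lemma \ref{l.signs} and Pringsheim's theorem, this coefficient of $\sM$ is non-positive for $l\geq1$, and at most $-\mu/2$ for $2l=d-2$. By Pringsheim's theorem in the variable $x$, the Taylor series of $\sM$ converges to $\sM$ on $[0,a)$. This proves \eqref{e.Mdec}.

Since $\eta>0$, we have $\sM(a,L)>0$. So $\sM$ is positive and decreasing on $[0,a]$, and the assertions on $B$ follow. The harmonic function $\im u'$ vanishes on the bottom and on the vertical sides of $(0,L)\times(0,1)$. On the top it equals $B'$, which is non-positive and not identically zero. So it is negative inside. Finally, $u'(i\sigma)$ is real, and its derivative in $\sigma$ is $-\partial_x\im u'(x+i\sigma)|_{x=0}\geq0$.
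\end{proof}

\begin{prop}\label{p.end}
If $L_*<\infty$, then $L_*\in\I$, and at $L_*$ we have $\eta=0$, $t'=0$ and $t''<0$.
\end{prop}

\begin{proof}
By Lemma \ref{l.basic}(3), along a sequence $L\uparrow L_*$ the waves converge locally uniformly to an entire solution $u$ of \eqref{e.wave}. We write $L=L_*$. This solution is concave on $[0,L]$, and its maximum $a$ lies in $(0,1]$ because $a$ increases along the branch. It still satisfies $B'\leq0$ on $[0,L]$, so the proof of \eqref{e.rect} applies to it. Therefore
\[
\tfrac12P(a)-a=u(L/2+i)-u(L/2)=-\int_0^1\im u'(L/2+i\sigma)\,d\sigma>0,
\]
which means that $a<1$. Hence $L_*\in\I$. Since $\I$ is open, the definition of $L_*$ gives $t'(L_*)=0$, that is, $\W=0$.

By Lemma \ref{l.var} and \eqref{e.quasi}, the meromorphic function $\psi/u'$ now has period $i$, and it decreases by $1$ under $s\mapsto s+L$. It must have a pole: otherwise its derivative would be an entire elliptic function, hence a constant, and no affine function has these two properties. By \eqref{e.rect} and Lemma \ref{l.basic}(1), the only zeros of $u'$ with $0\leq\im s<1$ are simple zeros at $L/2+L\Z$. So $a'=\psi(L/2)\neq0$. Thus $a'>0$ and $\eta=0$, and $\sM(a,L_*)=0$ by \eqref{e.etaM}.

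At fixed $x=u(s)\in(-a,a)$, the derivative in $L$ of $\sM\sqrt{a^2-x^2}$ is $\partial_LB-\psi B'/u'=\W/u'$, which vanishes at $L_*$. There we thus have $\partial_L\sM=-aa'\sM/(a^2-x^2)$. Letting $x\to a$ gives $\partial_L\sM=\frac12a'\partial_x\sM$ at $(a,L_*)$. Consequently
\[
\frac d{dL}\sM(a(L),L)\Big|_{L=L_*}=\frac32\,a'\,\partial_x\sM(a,L_*)<0,
\]
by \eqref{e.Mdec} and continuity. Together with \eqref{e.etaM} and \eqref{e.var}, this shows that $t''(L_*)<0$.
\end{proof}

\subsection{A formula for \texorpdfstring{$\eta$}{eta}}
It remains to find out whether $\eta$ vanishes. For this we expand \eqref{e.wave} around $u=1$. Let
\[
S(u)=\mu\big(u^{d-1}-1+(d-1)(1-u)\big).
\]
On $[-1,1]$ this function is decreasing and $0\leq S(u)\leq C(1-u)^2$. The function $\varphi=1-u$ satisfies $\varphi(s+i)+\varphi(s-i)-2\cos\theta\,\varphi(s)=S(u(s))$. So, by \eqref{e.fourier},
\begin{equation}\label{e.green}
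1-u=K*S(u).
\end{equation}
Define $q(s)=\partial_sS(u(L/2+s))$. It is positive on $(0,L)$, with $q(L-s)=q(s)=-q(s+L)$ and
\begin{equation}\label{e.qmass}
\int_0^{L/2}q(s)\,ds=S(0)-S(a).
\end{equation}
By Lemma \ref{l.basic}(2), this integral is bounded away from $0$ for large $L$.

\begin{lemma}\label{l.eta}
For every $L\in\I$,
\begin{equation}\label{e.eta}
\eta=\int_0^\infty\chi(s)q(s)\,ds.
\end{equation}
If $0<\lambda<\re\theta$, then there is $C$, independent of $L$ and locally bounded in $\beta$, such that
\begin{equation}\label{e.decay}
1-a\leq Ce^{-\lambda L/2},\qquad q(s)\leq C\min(s,1)\,e^{-2\lambda|s-L/2|}\quad(0\leq s\leq L).
\end{equation}
\end{lemma}

\begin{proof}
The function $-B'$ is obtained from $u$ by the multiplier $\nu\sinh\nu$. By \eqref{e.green}, a Fourier mode $\cos(\nu s)$ of $S(u(L/2+s))$ contributes $-\nu\sinh\nu/(2\cosh\nu-2\cos\theta)$ to $\eta$. By \eqref{e.fourier}, this equals $\int_0^\infty\chi(s)\,\partial_s\cos(\nu s)\,ds$. Summing over the modes proves \eqref{e.eta}.

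Set
\[
v(s)=e^{-\lambda L/2}\cosh(\lambda(s-L/2)),\qquad\Lambda=\int_\R(|K|+|K'|+|K''|)\cosh(\lambda s)\,ds<\infty.
\]
The convolution of $v$ with $|K|$, $|K'|$ or $|K''|$ is at most $\Lambda v$. Let $D=\sup_\R(1-u)/v$, which is finite. By Lemma \ref{l.basic}(2), there is $s_0$ independent of $L$ such that $S(u)\leq(1-u)/(2\Lambda)$ on $[s_0,L-s_0]$. Outside this interval, $v\geq\frac12e^{-\lambda s_0}$. Hence $S(u)\leq(D/(2\Lambda)+C)v$ on $\R$, and \eqref{e.green} gives $D\leq D/2+C\Lambda$. Using \eqref{e.green} once more, we see that $1-u$, $|u'|$ and $|u''|$ are at most $Cv$. Now \eqref{e.decay} follows from $|S'(u)|\leq C(1-u)$, $u'(L/2)=0$ and the symmetry of $q$.
\end{proof}

\section{The rough phase: volume and heights}\label{s.rough}

In this section $\beta\leq\beta_c$, so that $\theta$ is real. We show that the branch never ends, and then read off Theorem \ref{t.rough} from its behaviour at infinity.

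\begin{prop}\label{p.rough}
We have $L_*=\infty$. The limit $t_*=\lim_{L\to\infty}t(L)$ is finite, and $\log(t_*-t(L))\sim-\theta L$.
\end{prop}

\begin{proof}
The expansion $\chi(s)=\sum_{j\geq0}\big(e^{-(\theta+2\pi j)s}+e^{-(2\pi-\theta+2\pi j)s}\big)$ shows that $\chi$ is positive and decreasing. Since $q$ is antiperiodic, \eqref{e.eta} is an alternating sum, and
\[
0<(\chi(L/2)-\chi(L))\int_0^{L/2}q\,ds\leq\eta\leq\int_0^L\chi q\,ds.
\]
By Proposition \ref{p.end}, $L_*=\infty$. Using \eqref{e.qmass}, and \eqref{e.decay} with $2\lambda>\theta$, we also obtain
\[
ce^{-\theta L/2}\leq\eta\leq Ce^{-\theta L/2}
\]
for large $L$. Next, $K(s)\geq ce^{-\theta|s|}$ on $\R$, and $S(u(s))\geq S(0)$ for $s\in[-1,0]$. Hence \eqref{e.green} gives $1-a\geq ce^{-\theta L/2}$. Combined with \eqref{e.decay}, this shows that $1-a=e^{-\theta L/2+o(L)}$.

By \eqref{e.var},
\[
t_*-t(L)=\frac1\pi\int_L^\infty\ell\,\eta(\ell)\,a'(\ell)\,d\ell\leq CLe^{-\theta L/2}(1-a(L))=e^{-\theta L+o(L)}.
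\]
For $\varepsilon>0$, the part of the integral over $[L,(1+\varepsilon)L]$ is at least
\[
ce^{-\theta(1+\varepsilon)L/2}\big(a((1+\varepsilon)L)-a(L)\big)=e^{-\theta(1+\varepsilon/2)L+o(L)}.
\]
As $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.rough}]
\emph{Volume.} By Lemma \ref{l.basic}(2), $\av{u^d}\to1$ as $L\to\infty$. Integrating the last formula of \eqref{e.var} gives
\begin{equation}\label{e.deficit}
1-\av{u^d}\sim\frac{2d\,t_*}{\mu(d-2)}\,\omega.
\end{equation}
By Proposition \ref{p.rough}, $\theta L\sim|\log(g_*-g(L))|$. So \eqref{e.Sigma} yields $\Sigma(g_*)=\mu/t_*<\infty$ and
\[
\Sigma(g_*)-\Sigma(g)\sim\frac{2d}{d-2}\cdot\frac{\pi\theta}{|\log(g_*-g)|}\qquad(g\uparrow g_*).
\]
In particular $\Sigma$ is singular at $g_*$, so $g_c=g_*$ and $\Pi$ is finite. Karamata's theorem with $\alpha=0$ gives (1).

\emph{Two-point function.} The function $u^d$ has period $L$, so $A_j=0$ for odd $j$. For $l\geq1$,
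\[
A_{2l}=-\frac1L\int_{-L/2}^{L/2}(1-u^d)\cos(2l\omega s)\,ds.
\]
Here $0\leq1-u^d\leq C\min(1,s^{-2})$, and $\int_\R(1-\cos\nu s)s^{-2}ds=\pi|\nu|$. It follows that
\[
A_{2l}^2=(1-\av{u^d})^2+O(l\omega^3),
\]
uniformly in $l$ and in large $L$. We insert this in \eqref{e.T}, and we use \eqref{e.deficit} together with $\sum_{l\geq1}2le^{-2lx}=1/(2\sinh^2x)$. As $L\to\infty$, uniformly in $k\neq0$,
\begin{equation}\label{e.Tasym}
T_k(g(L))=(c_d+o(1))\frac{\omega^2}{\sinh^2(\omega k)}+O(|k|^{-3}).
\end{equation}
Letting $L\to\infty$ with $k$ fixed proves (2).

\emph{Limit law.} Put $\ell_n=\theta^{-1}\log n$ and fix $y\geq1$. For every $\varepsilon>0$,
\[
\int\big|\1_{N>n^y}-(1-e^{-N/n^y})\big|\,d\Pi\leq\Pi\big(n^{y-\varepsilon}<N\leq n^{y+\varepsilon}\big)+O(n^{-\varepsilon}).
\]
By (1), the left side is therefore $o(1/\ell_n)$. The value $g=g_ce^{-1/n^y}$ corresponds to $L\sim y\ell_n$. Summing $T_k(g_c)-T_k(g)$ over $k$ by means of \eqref{e.Tasym}, and using (1), we find that for every compact interval $I\subset\R\setminus\{0\}$,
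\[
\Pi\Big(N>n^y,\ \frac\sh{\ell_n}\in I\ \Big|\ N>n\Big)\longrightarrow\frac1{2\pi}\int_I\Big(\frac1{x^2}-\frac{\pi^2}{y^2\sinh^2(\pi x/y)}\Big)dx=\int_y^\infty\frac{dz}{z^2}\int_I\frac1z\,p\Big(\frac xz\Big)dx.
\]
With $\R$ in place of $I$, this expression equals $1/y$, which is the limit of $\Pi(N>n^y\mid N>n)$. So no mass escapes to $0$ or to infinity. Hence $(\log N/\log n,\sh/\ell_n)$ converges in law to $(\Upsilon,\Upsilon\xi)$, where $\Upsilon$ has density $z^{-2}\1_{z>1}$ and $\xi$ is independent of it with density $p$. Taking the ratio of the coordinates proves (3).
\end{proof}

\section{The smooth phase: pure gravity and the approach to criticality}\label{s.smooth}

In this section $\beta>\beta_c$, so that $\theta=\pi+i\delta$ and $F'(1)=1-(d-2)\mu/4<0$. We first show that the branch ends, and then locate its end when $\beta$ is close to $\beta_c$.

\subsection{The branch ends}

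\begin{prop}\label{p.finite}
We have $L_*<\infty$.
\end{prop}

\begin{proof}
Suppose that $L_*=\infty$. By Lemma \ref{l.shape}, $\im u\geq0$ on the boundary of the rectangle $(0,L/2)\times(0,1)$, and $\im u(i\sigma)\geq u'(0)\sigma$ on its left side. The maximum principle gives
\[
\im u(x+i\sigma)\geq\frac{u'(0)}\pi\,\frac{\sinh(\pi(L/2-x))}{\sinh(\pi L/2)}\,\sin(\pi\sigma).
\]
Dividing by $\sigma$ and letting $\sigma\to0$, we get $u'(x)\geq u'(0)\sinh(\pi(L/2-x))/\sinh(\pi L/2)$ on $[0,L/2]$. By concavity and Lemma \ref{l.basic}(2), $u'(0)\geq c$ for all large $L$.

By \eqref{e.fixed}, $u'$ and $u''$ are bounded on $\R$ uniformly in $L$. So, along a sequence $L\to\infty$, the waves converge locally in $C^1(\R)$ to an odd function $U$ such that
\[
U'(s)\geq ce^{-\pi|s|},\qquad U(+\infty)=1,\qquad U'=J*(F'(U)U').
\]
Choose $s_0$ such that $F'(U(s))\leq F'(1)/2<0$ for $|s|\geq s_0$. We have $4xe^{-\pi x}\leq J(x)\leq C(1+x)e^{-\pi x}$ for $x\geq0$. Hence, for large $s$,
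\[
0<U'(s)\leq Cse^{-\pi s}-c\int_{s_0}^s(s-x)e^{-\pi(s-x)}e^{-\pi x}\,dx=\Big(Cs-\frac c2(s-s_0)^2\Big)e^{-\pi s}.
\]
The right side is eventually negative, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.smooth}]
By Propositions \ref{p.finite} and \ref{p.end}, we have $L_*-L\sim C\sqrt{g_*-g(L)}$ as $L\uparrow L_*$. The function $\mu\av{u^d}/t$ is analytic at $L_*$, and its derivative there is positive by \eqref{e.var}, because $t'(L_*)=0$. So \eqref{e.Sigma} gives $\Sigma(g_*)<\infty$ and
\[
\Sigma(g_*)-\Sigma(g)\sim C\sqrt{g_*-g}.
\]
Thus $g_c=g_*$, the measure $\Pi$ is finite, and Karamata's theorem with $\alpha=1/2$ gives (1).

By monotone convergence, \eqref{e.T} holds at $L_*$. The coefficients $A_j$ with $j$ odd vanish. Moreover $A_2=\frac2L\int_0^{L/2}u^d\cos(2\omega s)\,ds<0$, because $u^d$ is strictly increasing on $[0,L/2]$. This proves (2), with
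\begin{equation}\label{e.mass}
m(\beta)=2\pi/L_*.
\end{equation}

By \eqref{e.T}, the sum $\sum_{|j|>k}T_j(g(L))$ extends holomorphically to a complex neighbourhood of $L_*$ that does not depend on $k$, and it is bounded there by $Ce^{-ck}$. By Cauchy's estimate, its derivative near $L_*$ obeys the same kind of bound. Taking $g(L)=g_ce^{-1/n}$ with $n$ large, we get
\[
(1-e^{-1})\,\Pi(N>n,|\sh|>k)\leq\sum_{|j|>k}\big(T_j(g_c)-T_j(g(L))\big)\leq Ce^{-ck}(L_*-L)\leq Ce^{-ck}n^{-1/2}.
\]
With (1), this proves (3) for large $n$. For the remaining values of $n$, it follows from (2).
\end{proof}

\subsection{Near the critical point}

\begin{proof}[Proof of Theorem \ref{t.near}]
We have $\cosh\delta-1=(d-2)(\cosh\beta-\cosh\beta_c)$ and $(d-2)\sinh\beta_c=2\sqrt{d-1}$. Hence $\delta\sim2(d-1)^{1/4}\sqrt{\beta-\beta_c}$. By \eqref{e.mass}, it suffices to show that $\delta L_*\to\pi$. In this proof the constants are uniform in $\beta\in(\beta_c,\beta_c+1]$, and $\chi(s)=\cos(\delta s)/\sinh(\pi s)$.

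We first check that $L_*\to\infty$. By \eqref{e.eta},
\[
\eta=\int_0^Lq(s)\sum_{j\geq0}(-1)^j\chi(s+jL)\,ds.
\]
Suppose that $L$ stays in a compact subset of $(0,\infty)$. With $\delta$ replaced by $0$, the sum is bounded below by a positive constant on $(0,L]$, and this replacement changes it by $O(\delta^2)$ uniformly. So $\eta>0$ for small $\delta$. Since $\eta(L_*)=0$, we conclude that $L_*\to\infty$.

Now take $L\leq L_*$ large, and apply \eqref{e.decay} with $\lambda=3\pi/4$. We have
\[
\frac1{\sinh(\pi s)}=2e^{-\pi s}+O\Big(\frac{e^{-3\pi s}}{\min(s,1)}\Big),\qquad\cos(\delta s)=\cos(\delta L/2)+O(\delta|s-L/2|).
\]
Inserting these in \eqref{e.eta}, where the range $s>L$ contributes $O(e^{-\pi L})$, gives
\[
e^{\pi L/2}\eta=2\cos(\delta L/2)\int_0^Le^{-\pi(s-L/2)}q(s)\,ds+O\big(\delta+e^{-\pi L/4}\big).
\]
The integral is bounded below by a positive constant, by \eqref{e.qmass}. At $L=L_*$ the left side vanishes, so $\cos(\delta L_*/2)\to0$ and $\liminf\delta L_*\geq\pi$. If we had $\delta L_*>\pi+\varepsilon$ along a sequence, for some $\varepsilon\in(0,\pi)$, then $\eta$ would eventually be negative at $L=(\pi+\varepsilon)/\delta<L_*$. This is impossible, since $\eta>0$ on $(L_0,L_*)$. Hence $\delta L_*\to\pi$.
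\end{proof}

\end{document}
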